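\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{On the onset of chaos in random neural networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the transition to chaos in the Sompolinsky--Crisanti--Sommers network with $n$ neurons, started near rest, has width $n^{-1/4+o(1)}$. Between the linear instability and this scale the network converges to a limit cycle determined by the rightmost eigenvalue of its Gaussian coupling matrix. Just beyond this scale nearby orbits separate exponentially for polynomially many Lyapunov times.
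\end{abstract}

\maketitle

\section{Introduction}

Since the work of May \cite{May}, the stability of a large system with unknown interactions is often studied through the equation
\begin{equation}\label{lin}
\dot x=(-I+gX)x,
\end{equation}
where $X$ is an $n\times n$ matrix with i.i.d.\ centred entries of variance $1/n$ and $g>0$ is the gain. If $\lambda$ is the rightmost eigenvalue of $X$, the origin loses stability at $g_c=1/\Re\lambda$. For complex entries, Cipolloni, Erd\H os, Schr\"oder and Xu \cite{CESX} proved that typically
\begin{equation}\label{gamma}
\Re\lambda=1+\sqrt{\frac{\gamma_n}{4n}}+O\Big(\frac1{\sqrt{n\log n}}\Big),\qquad
\gamma_n=\frac{\log n-5\log\log n-\log(2\pi^4)}2 .
\end{equation}
For real Gaussian entries the same expansion holds, with Gumbel fluctuations \cite{AP,Dir}. For the Gumbel law of the spectral radius see \cite{RS,CEX}. The linear theory thus passes from decay to explosion in a window of gains of width $(n\log n)^{-1/2}$.

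In the neural application behind \eqref{lin} nothing explodes. The equation is the linearization at rest of the network of Sompolinsky, Crisanti and Sommers \cite{SCS},
\begin{equation}\label{scs}
\dot x=-x+gX\phi(x),\qquad x\in\R^n,
\end{equation}
where $X$ is real Gaussian and $\phi=\tanh$ acts entrywise. Their mean-field theory takes $n\to\infty$ first and predicts chaos for every $g>1$, with a Lyapunov exponent of order $(g-1)^2$. At finite $n$, simulations of this and related models show an intermediate regime with stable oscillations, which shrinks as $n$ grows \cite{SCS,DCQS,WG,EWA}. Rigorous mean-field limits on bounded time intervals go back to \cite{BG}; see \cite{Tou} for a survey and \cite{Cl} for recent work on the Lyapunov spectrum. Such limits do not see the intermediate regime. To our knowledge its width has not been determined.

We prove that the width is $n^{-1/4+o(1)}$, much larger than the linear window. If $g>g_c$ and $g-1\le n^{-1/4-\tau}$, a generic small perturbation of the rest state converges to a stable limit cycle. Its mean square amplitude is asymptotic to $g/g_c-1$, its frequency is asymptotic to $\Im\lambda$, and it lies close to the eigenplane of $\lambda$. So one pair of eigenvalues controls the nonlinear dynamics for all time, although the circular law predicts up to $n^{5/8-O(\tau)}$ unstable directions at the origin. If instead $n^{-1/4+\tau}\le g-1\le n^{-\tau}$, the same orbits become almost orthogonal to that plane, and they amplify perturbations at a rate at least of order $(g-1)^2$.

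\medskip

We now explain the exponent and the method. Put $\eps=g/g_c-1$. At mean square amplitude $\eps$, the nonlinearity is a scalar reduction of the gain plus a roughly isotropic vector of relative size $\eps$. Near $\lambda$ the resolvent of $X$ amplifies an isotropic vector by about $n^{1/4}$, so the relevant parameter is $\eps n^{1/4}$. However, the operator norm of the resolvent is about $n^{3/4}$ and the spectral gap is about $n^{-1/2}$. The usual proof of the Hopf bifurcation theorem therefore stops far below our scale.

For the ordered regime we construct a random norm on $\C^n$ in which the \emph{worst case} amplification of the nonlinearity is only $n^{1/4+o(1)}$. Its unit ball is generated by all terms of the perturbation series. In this norm the limit cycle is found by a contraction argument. Removing the linear part of a nonlinearity in a Haar distributed basis is an idea familiar from orthogonal message passing \cite{MP}, and our moment bounds use the invariant theory behind the Weingarten calculus \cite{CS}. The spectral input is a real analogue of the lower tail bound for the least singular value in \cite{CESX}.

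For the chaotic regime we need mean-field equations up to times of almost $\sqrt n$. We reveal $X$ along the orbit, as in Bolthausen's conditioning method \cite{Bo}. The Gram matrices in that method are extremely ill-conditioned here, so we avoid inverting them. Instead we prove that on \emph{every} adaptively explored space of dimension at most $n^{1/2-\tau}$, the matrix $X$ is conjugate to a shift by an almost isometric map. This leads to a time-dependent version of the Schr\"odinger operator of \cite{SCS}, and exponential growth then follows from Jensen's inequality.

\subsection*{Notations and conventions}
We write $|x|$ for the Euclidean norm, $x\cdot y=\sum x_iy_i$ (also for complex vectors), and $q(x)=|x|^2/n$. For a matrix, $\|M\|$ and $\|M\|_\HS$ are the operator and Hilbert--Schmidt norms, and
\[
\|M\|_\diamond=\|M\|_\HS+|\Tr M|.
\]
The orthogonal projection onto a space $W$ is $\Pi_W$. An event holds \emph{with high probability} if its probability tends to one. The exponent $\xi>0$ is arbitrarily small and fixed, and $n$ is large. Constants $C$ may change from line to line. In exponents they are absolute.

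\section{Main result and the proof ingredients}

\subsection{Statement of the main result}
Let $X$ have independent real $\mathcal N(0,1/n)$ entries and let $\Phi^t$ be the flow of \eqref{scs}. With high probability the rightmost eigenvalues form a simple pair $\lambda,\bar\lambda$, where $\lambda=\Lambda+\ii\omega$ and $\omega>0$. Let $r,\bar r$ be unit eigenvectors, $E\subset\R^n$ the associated invariant plane, $P=P_++P_-$ the spectral projection, and $Q=I-P$. Set
\[
\eps=g\Lambda-1 .
\]
The origin is stable when $\eps<0$. When $\eps>0$ we consider the orbit $x(t)=\Phi^t(a\zeta)$ with $a>0$ small, and we let $t_a$ be the first time at which $q(x(t))=\eps/2$.

\begin{theorem}\label{main}
Fix $0<\tau\le1/8$ and $\xi>0$, and let $g=g_n$ be deterministic. There are $c=c(\tau)>0$ and absolute constants $c_0,C>0$ such that, with high probability, the following holds for every $\zeta\in\R^n$ with $P\zeta\ne0$ and all $0<a<a_0(X,g,\zeta)$.
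\begin{enumerate}
\item[(i)] Suppose that $g\le1+n^{-1/4-\tau}$ and $\eps>0$. Then $x(t)$ converges to an exponentially attracting periodic orbit $\Gamma$, which does not depend on $\zeta$ or $a$. Its period is $(1+o(1))2\pi/\omega$, and $q=(1+o(1))\eps$ on $\Gamma$. Moreover,
\[
\sup_{t\ge t_a}\frac{\dist(x(t),E)}{|x(t)|}\le n^{1/4+\xi}\eps,\qquad
\sup_{0\le t\le\sqrt n}\|\mathrm D\Phi^t(x(t_a))\|\le n^C .
\]
\item[(ii)] Suppose that $1+n^{-1/4+\tau}\le g\le1+n^{-\tau}$, and put $T=n^c\eps^{-2}\le\sqrt n$. Then
\[
\frac{|\Pi_Ex(t_a+T)|}{|x(t_a+T)|}\le n^{-c},\qquad
\|\mathrm D\Phi^T(x(t_a))\|\ge\exp(c_0\eps^2T).
\]
\end{enumerate}
\end{theorem}

The two parts concern the same orbits and have incompatible conclusions, so the exponent $1/4$ is sharp in both. Part (i) is an infinite time statement. Part (ii) covers $n^c$ Lyapunov times, and we do not claim a positive Lyapunov exponent in the limit $t\to\infty$ at fixed $n$. We also do not treat large initial data or non-Gaussian entries.

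Part (i) and fact (K1) below give the law of the frequency.

\begin{corollary}
If $n^{-1/2+\tau}\le g-1\le n^{-1/4-\tau}$, the angular frequency of $\Gamma$, multiplied by $(\gamma_nn)^{1/4}$, converges in law to the distribution with density $2\pi^{-1/2}e^{-y^2}$ on $(0,\infty)$.
\end{corollary}

\subsection{Proof ingredients}
We use three known facts on the real Ginibre ensemble.

\smallskip
(K1) \cite[Theorems 1 and 2]{Dir}. Write the eigenvalues as $1+\sqrt{\gamma_n/4n}+s/\sqrt{4\gamma_nn}+\ii y(\gamma_nn)^{-1/4}$. On every set $\{s\ge s_0,\ y\ge0\}$ the points $(s,y)$ converge to a Poisson process of intensity $\pi^{-1/2}e^{-s-y^2}$.

\smallskip
(K2) \cite[Theorem 1.1]{RS}. The spectral radius $\rho$ satisfies $n(\rho^2-1)^2/\log n\to1$ in probability.

\smallskip
(K3) The partial Schur decomposition \cite{Ed}. For $\Im z>0$ let $\P_z$ be the law of
\[
O\begin{pmatrix}A&B\\0&X'\end{pmatrix}O^{\mathsf T},\qquad
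A=\begin{pmatrix}\Re z&b_1\\-b_2&\Re z\end{pmatrix},\quad b_1b_2=(\Im z)^2,\quad b_1\ge b_2>0 .
\]
Here $O$ is Haar orthogonal, $B$ and $X'$ have i.i.d.\ $\mathcal N(0,1/n)$ entries, $s=b_1-b_2$ has density proportional to $s(s^2+4(\Im z)^2)^{-1/2}e^{-ns^2/2}$, and these variables are independent. If $\varrho_1$ is the intensity of non-real eigenvalues, then for $\mathcal G\ge0$
\begin{equation}\label{palm}
\E\sum_{\Im\lambda_i>0}\mathcal G(X,\lambda_i)=\int_{\Im z>0}\varrho_1(z)\,
\frac{\E_z[\,|\det(I-X'/z)|^2\mathcal G(X,z)]}{\E_z|\det(I-X'/z)|^2}\dd^2z .
\end{equation}

Put $\eta=n^{-1/2}/\log n$. By (K1), with high probability all eigenvalues other than $\lambda,\bar\lambda$ have real part at most $\Lambda-3\eta$, we have $|\Lambda-1/g|\ge3\eta$, and
\begin{equation}\label{typ}
\sqrt{\frac{\log n-6\log\log n}{8n}}\le\Lambda-1\le\sqrt{\frac{\log n}{8n}},\qquad
\frac{n^{-1/4}}{\log n}\le\omega\le n^{-1/4}.
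\end{equation}
Since $\P_z(b_1-b_2>s)\le e^{-ns^2/2}$, with high probability the block $A=X|_E$ also satisfies
\begin{equation}\label{block}
b_1-b_2\le n^{-1/2}\log n,\qquad |r\cdot r|=\frac{b_1-b_2}{b_1+b_2}\le n^{-1/4}\log^2n .
\end{equation}

Our first new ingredient is a resolvent bound, proved in the appendix.

\begin{proposition}\label{res}
With high probability, $\|X(z-X)^{-1}\|_\diamond\le n^{3/4+\xi}/|z|$ for all $z$ with $\Re z\ge\Lambda-\eta$ and $|z-\lambda|,|z-\bar\lambda|\ge\eta$.
\end{proposition}

The second is the adapted norm. Let $O$ be Haar orthogonal with rows $o_i$, and put $|y|_\infty=\sqrt n\max_i|o_i\cdot y|$. For odd $k\ge3$ define the symmetric multilinear maps
\[
B_k(y_1,\dots,y_k)=n^{(k-1)/2}\sum_io_i\prod_{j=1}^k(o_i\cdot y_j),\qquad
H_k=B_k-\mathbf 1(k\le3/\xi)\,\E B_k .
\]

\begin{proposition}\label{norm}
Let $r\in\C^n$ be a deterministic unit vector and $\mathfrak M$ a deterministic set of at most $n^C$ matrices with $\|M\|_\diamond\le1$. With high probability there is a norm $\|\cdot\|_*$ on $\C^n$ with
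\[
|y|\le\|y\|_*\le n^2|y|,\qquad |y|_\infty\le n^\xi\|y\|_*,\qquad \|r\|_*=\|\bar r\|_*=1,
\]
such that for all odd $k\ge3$ and all $M$ within operator norm distance $n^{-3}$ of $\mathfrak M$,
\[
\|MH_k(y_1,\dots,y_k)\|_*\le2n^{-1/2+2k\xi}\prod_j\|y_j\|_* .
\]
\end{proposition}

The third ingredient concerns the planted law $\P_z$, under which $E$ denotes the invariant plane of the block $A$. An \emph{exploration} with $m$ rounds starts from the knowledge of $E$ and $A$, with $K_0=V_0=E$. In round $j$ it chooses, as functions of the past, unit vectors $f_j\perp K_{j-1}$ and $e_j\in(K_{j-1}+\R f_j)\ominus V_{j-1}$. It then observes $Xe_j$ and sets
\[
V_j=V_{j-1}+\R e_j,\qquad K_j=K_{j-1}+\R f_j+\R Xe_j .
\]
Any vector determined by the past can be placed in $V_j$ in one round. The vectors $Xe_j$ are independent $\mathcal N(0,I/n)$. Write $V=V_m$, $K=K_m$, $F=\operatorname{span}(f_j)$ and $W=XV$. Almost surely $K$ is the algebraic direct sum of $F$ and $W$.

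We call the index $j\in\Z$ in $\ell^2(\Z;\R^m)$ the \emph{degree}, and we let $S$ be the shift that raises it by one. Define linear maps $\pi:K\to E$ and $\iota:K\to\ell^2(\Z;\R^m)$ recursively. On $E$ put $\pi=I$ and $\iota=0$. Put $\pi f_j=0$, and let $\iota f_j$ be the $j$-th basis vector in degree zero. Finally,
\[
\pi Xv=A\pi v,\qquad \iota Xv=S\iota v\qquad(v\in V).
\]

\begin{proposition}\label{shift}
Suppose that $n^c\le L\le\sqrt m$ and $\mu:=L^3m/\sqrt n\le n^{-c}$ for some fixed $c>0$. Condition on values $b_1,b_2$ with $\|A\|\le1+L/\sqrt n$. For any exploration, with probability at least $1-e^{-L}$,
\[
|\pi y|^2+|\iota y|^2=(1+O(\mu))|y|^2,\qquad |\pi y-\Pi_Ey|\le\mu|y|\qquad(y\in K),
\]
and $\|\Pi_W\Pi_F\|\le C\sqrt{m/n}$.
\end{proposition}

We prove the two parts of Theorem~\ref{main} in Sections~\ref{sec:order} and~\ref{sec:chaos}. Propositions~\ref{norm} and~\ref{shift} are proved in Sections~\ref{sec:norm} and~\ref{sec:shift}.

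\section{The limit cycle: Proof of Theorem~\ref{main}(i)}\label{sec:order}

Write $X=OYO^{\mathsf T}$, where $Y$ is a Ginibre matrix and $O$ is an independent Haar matrix. Fix $Y$ with the spectral properties listed above. In this section $r,E,P,Q$ refer to $Y$. We may assume $\xi\le\tau/100$, and we have $\eta\le\eps\le2n^{-1/4-\tau}$. Set
\[
Z=Y-\Lambda,\qquad T_0=\eta^{-1}\log\log n,\qquad \kappa=n^{1/4+11\xi}\eps\le n^{-\tau/2}.
\]

Integrating Proposition~\ref{res} around $\lambda$ and $\bar\lambda$ gives $\|YP_\pm\|_\diamond\le C\eta n^{3/4+\xi}$. Subtracting the two poles gives $|z|\,\|YQ(z-Y)^{-1}\|_\diamond\le Cn^{3/4+\xi}$ on the line $\Re z=\Lambda-\eta$. We normalize these matrices and apply Proposition~\ref{norm} to a net of polynomial size. For all $z$ on that line we obtain
\begin{equation}\label{gain}
|z|\,\|YQ(z-Y)^{-1}H_k(y_1,\dots,y_k)\|_*+\eta^{-1}\|YP_\pm H_k(y_1,\dots,y_k)\|_*
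\le n^{1/4+2\xi+2k\xi}\prod_j\|y_j\|_* .
\end{equation}

Let $x=\sqrt n\,Ov$ and $\phi(s)=s+\sum_{k\ge3}a_ks^k$, where $k$ is odd and $|a_k|\le1$. For $|v|_\infty<1$,
\[
n^{-1/2}O^{\mathsf T}\phi(x)=\alpha_n(v\cdot v)\,v+\sum_ka_kH_k(v,\dots,v).
\]
Here the polynomial $\alpha_n(q)=1-\frac n{n+2}q+O(q^2)$ collects the subtracted expectations. Dividing the vector field by $g\alpha_n(v\cdot v)=1+o(1)$ does not change its orbits in the region $|v|^2\le C\eps$. We therefore study
\begin{equation}\label{resc}
\dot v=-\frac v{g\alpha_n(v\cdot v)}+Yv+\frac1{\alpha_n(v\cdot v)}\sum_ka_kYH_k(v,\dots,v),
\end{equation}
allowing complex initial data.

\subsection{Norms in time}
Let $f$ be a function on an interval $I$ with values in $\C$ or in $(\C^n,\|\cdot\|_*)$. Let $\|f\|_{\mathcal A(I)}$ be the infimum of the total variations of measures $\nu$ such that $f(t)=\int e^{\ii\theta t}\dd\nu(\theta)$ on $I$. This Wiener norm is complete and submultiplicative, and it dominates the supremum norm. For $b\ge0$ we have $\|e^{-bt}\|_{\mathcal A(\R_+)}=1$. We write $\|f\|_{\mathcal A}$ when $I=[0,T_0]$. For scalar $f$,
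\begin{equation}\label{wiener}
\|f\|_{\mathcal A}\le C(\|f\|_\infty+T_0\|f'\|_\infty),\qquad
\|f\|_{\mathcal A}\le C(\|f\|_\infty+\|f'\|_1+\|f'\|_\infty)\log n .
\end{equation}
To see this, extend $f$ linearly to zero over intervals of length $T_0$. Then use $|\hat f(\theta)|\le\min(\|f\|_1,\|f'\|_1/|\theta|)$ at low frequencies, and Plancherel's identity for $f'$ when $|\theta|\ge1/T_0$, respectively $|\theta|\ge1$.

For $y$ in the range of $Q$ define $\tn y=\|e^{t(Z+\eta)}y\|_{\mathcal A(\R_+)}$. Then
\begin{equation}\label{triple}
|y|\le\tn y\le n^C|y|,\qquad \tn{e^{tZ}y}\le e^{-\eta t}\tn y .
\end{equation}
The polynomial bound holds because, by Proposition~\ref{res}, the Fourier transform of $(e^{t(Z+\eta)}-e^{-t})y\mathbf 1_{t\ge0}$ has norm at most $n^C|y|/(1+\theta^2)$.

\begin{lemma}\label{duh}
Let $h$ be scalar with $\|h\|_{\mathcal A}\le1$, and let
$u(t)=\int_0^te^{(t-s)Z}Yh(s)H_k(w(s),\dots,w(s))\dd s$. Then
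\[
\|u\|_{\mathcal A}+\sup_{t\le T_0}\tn{Qu(t)}\le n^{1/4+3\xi}\big(n^{2\xi}\|w\|_{\mathcal A}\big)^k .
\]
\end{lemma}

\begin{proof}
By multilinearity it suffices to treat the forcing $e^{\ii\theta_0s}H$, where $H=H_k(y_1,\dots,y_k)$ and $\|y_j\|_*\le1$. Switch the forcing off outside $[0,t_0]$, where $t_0\le T_0$. On the whole line, $e^{\eta t}Qu(t)$ then has Fourier transform
\[
\Big(\int_0^{t_0}e^{(\eta+\ii\theta_0-\ii\theta)s}\dd s\Big)\,YQ(\Lambda-\eta+\ii\theta-Y)^{-1}H .
\]
The scalar factor is at most $C\log n/(\eta+|\theta-\theta_0|)$. By \eqref{gain} the transform has $L^1$ norm at most $Cn^{1/4+2\xi+2k\xi}\log^2n$. This bounds $\|Qu\|_{\mathcal A}$. It also bounds $\tn{Qu(t_0)}$, because $u(t_0+t)=e^{tZ}u(t_0)$ for $t\ge0$.

Next, $P_\pm u(t)=e^{\pm\ii\omega t}\big(\int_0^te^{\ii\theta s}\dd s\big)YP_\pm H$ with $\theta=\theta_0\mp\omega$. The integral has Wiener norm at most $CT_0$. This is explicit for $|\theta|\ge1/T_0$ and follows from \eqref{wiener} otherwise. Now use \eqref{gain} again.
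\end{proof}

\subsection{The flow up to time $T_0$}
Put $e(\theta)=(e^{\ii\theta}r+e^{-\ii\theta}\bar r)/\sqrt2$. We use the coordinates
\[
v=\sqrt\eps\,e^{\ell/2}\,(e(\theta)+y),\qquad y\in\operatorname{Ran}Q .
\]

\begin{lemma}\label{flow}
Let $b=2\eps/g$. Suppose that $\Re\ell\le1$, $|\Im\ell|\le1$, $|\Im\theta|\le1$ and $\tn y\le\kappa$. Then \eqref{resc} has a solution on $[0,T_0]$. Its coordinates are holomorphic in the initial ones, and uniformly
\begin{gather*}
e^{-\ell(t)}=(1+o(1))\big(1+(e^{-\ell}-1)e^{-bt}\big),\qquad \theta(t)=\theta+\omega t+o(1),\\
\tn{y(t)}\le e^{-\eta t}\tn y+o(\kappa).
\end{gather*}
\end{lemma}

\begin{proof}
Write $v=\sigma w$, where $\sigma(0)=\sqrt\eps\,e^{\ell/2}$ and $\dot\sigma/\sigma=\Lambda-1/(g\alpha_n(q))$ with $q=v\cdot v$. For $\psi=\sigma^{-2}$ we have $q=w\cdot w/\psi$ and
\[
\dot w=Zw+\sum_k\frac{a_k\psi^{-(k-1)/2}}{\alpha_n(q)}YH_k(w,\dots,w),\qquad
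\dot\psi=-b\psi+\frac2g(1+h),
\]
where $1+h=(w\cdot w)(\alpha_n(q)^{-1}-1)/q$. Without the terms $H_k$ and $h$ the solution would be
\[
w^0=e(\theta+\omega t)+e^{tZ}y,\qquad \psi^0=\eps^{-1}\big(1+(e^{-\ell}-1)e^{-bt}\big).
\]
The number $\eps\psi^0$ moves along the segment from $e^{-\ell}$ to $1$. This segment lies in the sector $|\arg|\le1$ and stays away from zero. Hence \eqref{wiener} gives $\|1/\psi^0\|_{\mathcal A}\le C\eps\log n$.

Put $w=w^0+u$ and $\psi=\psi^0(1+\chi)$. Duhamel's formula turns the two equations into a fixed point problem $(u,\chi)\mapsto(\tilde u,\tilde\chi)$. We consider it on the set
\[
\|u\|_{\mathcal A}\le\kappa,\qquad\|\chi\|_{\mathcal A}\le\kappa\log^2n .
\]
There $\|w\|_{\mathcal A}\le C$ and $\|1/\psi\|_{\mathcal A}+\|q\|_{\mathcal A}\le C\eps\log n$. By \eqref{block} we have $|r\cdot r|\le\kappa$, so $\|h\|_{\mathcal A}\le C\kappa$. Summing Lemma~\ref{duh} over $k\ge3$ gives
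\[
\|\tilde u\|_{\mathcal A}+\sup_t\tn{Q\tilde u(t)}\le n^{1/4+10\xi}\eps=n^{-\xi}\kappa .
\]
The function $\int_0^te^{-b(t-s)}e^{\ii\theta s}\dd s=(e^{\ii\theta t}-e^{-bt})/(b+\ii\theta)$ has Wiener norm at most $2/b$. Therefore $\|\tilde\chi\|_{\mathcal A}\le C\kappa\log n$.

The map is holomorphic and sends the set into an $o(1)$ multiple of itself. By Cauchy's estimate it is a contraction on the set with half the radii. Its fixed point solves \eqref{resc}, and $|v|_\infty\le Cn^\xi\sqrt\eps<1$. Finally $|Pu|\le2n^{-\xi}\kappa$, so $Pw(t)=(1+o(1))\,e(\theta+\omega t+o(1))$. The three estimates follow.
\end{proof}

\subsection{Conclusion of the proof}
Let $\Psi$ be the time $T_0$ map of \eqref{resc}, and note that $e^{-bT_0}\le e^{-\eta T_0}=o(1)$. In the coordinates $(\ell,\theta,y/\kappa)$, Lemma~\ref{flow} says that $\Psi$ is uniformly $o(1)$-close to
\[
\Psi_0(\ell,\theta,y/\kappa)=(0,\theta+\omega T_0,0)
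\]
on the complex domain $|\ell|\le1$, $|\Im\theta|\le1$, $\tn{y/\kappa}\le1$. By Cauchy's estimate it is $o(1)$-close in $C^1$ on the real solid torus $U=\{|\ell|\le3/4,\ \tn{y/\kappa}\le3/4\}$. The graph transform is therefore a contraction on $1$-Lipschitz graphs over the $\theta$-circle. Its fixed point is an invariant circle $\Gamma$, and $\Psi$ multiplies the vertical distance to $\Gamma$ by $o(1)$.

For $t\le T_0$, the image of $\Gamma$ under the time $t$ map is a compact $\Psi$-invariant subset of $U$, so it lies in $\Gamma$. Along $\Gamma$ the angle advances by $\omega t+o(1)$, and $\omega T_0\to\infty$. Thus $\Gamma$ is a periodic orbit with the stated period and amplitude.

By Lemma~\ref{flow}, $\Psi$ maps the real cone $\mathcal C=\{\ell\le1,\ \tn y\le\kappa/2\}$ into itself. Every orbit starting in $\mathcal C$ keeps $\tn y\le3\kappa/4$ at all times and eventually enters $U$. For fixed $t$ we have $a^{-1}\Phi^t(a\zeta)\to e^{t(gX-I)}\zeta$ as $a\to0$. If $P\zeta\neq0$, the $y$-coordinate of this limit tends to zero as $t\to\infty$. So for small $a$ the orbit enters $\mathcal C$ before time $t_a$. This proves convergence to $\Gamma$ and, after renaming $\xi$, the bound on the distance to $E$.

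The point $x(t_a)$ lies in $U$. By \eqref{triple}, Lemma~\ref{flow} applies on a complex Euclidean ball of radius $n^{-C}$ around it. Cauchy's estimate bounds the derivatives of the solution and of the time change by $n^C$, up to time $T_0\ge2\sqrt n$. This gives the last assertion. \qed

\section{Exponential separation: Proof of Theorem~\ref{main}(ii)}\label{sec:chaos}

Let $d$ be a large absolute constant; the exponents $C$ below do not depend on $d$. In this section we set
\[
c=\frac\tau{100d},\quad N=n^c,\quad L=N^d,\quad \kappa=n^{-\tau/2},\quad
T=\frac N{\eps^2},\quad R=\frac{N^2}\eps,\quad m=\frac{N^{5d}}{\eps^2},
\]
ignoring integer parts. Since $n^{-1/4+\tau}\le\eps\le2n^{-\tau}$, we have
\begin{equation}\label{par}
\mu\le\kappa,\qquad\sqrt\eps\le2\kappa,\qquad
\eps\sqrt{\frac{m\log n}n}+\frac{m\log n}n+\frac{\log n}{\sqrt n}\le\kappa\eps^2 .
\end{equation}

\subsection{Reduction to a planted plane}
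In the next lemma, $z=\Lambda+\ii\omega$ satisfies \eqref{typ}, $\eps=g\Lambda-1$, and we condition on $b_1,b_2$ satisfying \eqref{block}.

\begin{lemma}\label{pseudo}
Let $p\in E$ be determined by $E$ and $A$, with $|p|=e^{-\sqrt L}$. With $\P_z$-probability at least $1-n^Ce^{-L}$ there are curves $x,y$ on $[0,3T/2]$ with $x(0)=p$ and
\begin{equation}\label{defect}
\dot x=-x+gX\phi(x)+O(e^{-L}|x|),\qquad \dot y=-y+gX\phi'(x)y+O(e^{-L}|y|),
\end{equation}
which have the following properties.
\begin{enumerate}
\item[(a)] $q(x)\le2\eps$ throughout, and $q(x)\ge3\eps/4$ for $t\ge2L/\eps$.
\item[(b)] $|y|\le2|x|$ for $t\le2L/\eps$. For $t\ge T$ we have $|y|\ge e^{2c_0N}|x|$ and $|\Pi_Ex|\le N^{-2}|x|$.
\item[(c)] If $\|X^{-1}\|\le n^2$, the exact propagator of the linearized equation along $x$ satisfies $\|J(t,s)\|\le e^{N^5}|x(t)|/|x(s)|$ for $s\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
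Apply the lemma to an $e^{-2\sqrt L}$-net of the circle $|p|=e^{-\sqrt L}$ in $E$. The total failure probability is at most $e^{-L/2}$.

We transfer this bound to the Ginibre law. As in \cite{BCG}, the coefficients of the polynomial $\det(I-sX)$ are orthogonal and have second moments at most one. With high probability its derivative is therefore at most $n^3$ on $|s|\le1$. Evaluating at $s=1/\lambda$ and using \eqref{typ} gives $|\det(I-X'/\lambda)|\le n^4$. The denominator in \eqref{palm} is at least one and $\int\varrho_1\le n$. Hence the conclusions of the lemma hold on the net in the rightmost eigenplane of $X$, except with probability $o(1)+n^9e^{-L/2}$. Also $\|X\|\le3$ and $\|X^{-1}\|\le n^2$ with high probability.

Let $Z=X-\Lambda$. As in \eqref{triple}, $|v|':=\sup_{t\ge0}e^{\eta t}|e^{tZ}Qv|\le n^C|v|$. Let $|\cdot|_E$ be the Euclidean structure on $E$ in which $A/|\lambda|$ is a rotation. By \eqref{block} we can choose it within a factor $1+O(n^{-1/5})$ of $|\cdot|$. Denote the true orbit by $\hat x$. Its vector field is $(\eps+gZ)\hat x+O(|\hat x|^3)$. So the ratio $s=|\hat x|'/|P\hat x|_E$ has upper derivative at most $-\eta s+n^C|\hat x|^2$ while $s\le1$.

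As long as $|\hat x|\le2e^{-\sqrt L}$, the cone $s\le e^{-\sqrt L}/2$ is thus invariant, and $|P\hat x|_E$ grows exponentially in it. For small $a$ the orbit enters this cone, as at the end of Section~\ref{sec:order}. It therefore passes within $Ce^{-2\sqrt L}$ of a net point $p$ before time $t_a$. Call this moment time zero.

The relative error $\delta=|\hat x-x|/|x|$ satisfies, by (c) and Duhamel's formula,
\[
\delta(t)\le n^Ce^{N^5}\Big(e^{-\sqrt L}+\sup_{s\le t}\delta(s)^2\Big).
\]
By continuity $\delta\le e^{-\sqrt L/2}$ throughout. In the same way, the exact tangent solution along $\hat x$ with initial value $y(0)$ differs from $y$ by $o(|x|)$. By (a) we have $t_a\le2L/\eps$, and now (b) gives both assertions.
\end{proof}

The rest of this section proves Lemma~\ref{pseudo}.

\subsection{The orbit as an exploration}
Put $k_1=N^{3d}$. We compute $x$ and $k_1$ tangent curves by the Taylor scheme of order $L$, with a small absolute step size $h_0$. The tangent curves start from
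\begin{equation}\label{init}
|p|_E\,T^{-1/2}\sum_{j=1}^{T}X^jf_i,\qquad 1\le i\le k_1 .
\end{equation}
Each Taylor coefficient requires one product with $X$. So this is an exploration with at most $m$ rounds, which we pad to exactly $m$, and all curves lie in $W$.

The space $W$ is the range of an $n\times(m+2)$ standard Gaussian matrix $G$. Its columns are two Gaussian generators of $E$ and the vectors $\sqrt nXe_j$. We work on the event of Proposition~\ref{shift}. We also assume that $\|X\|\le3$, that $\|G^{\mathsf T}G/n-I\|\le C\sqrt{m/n}$, and that all rows of $G$ have norm at most $C\sqrt m$. These bounds fail with probability at most $e^{-L}$.

Call a step from $x$ \emph{admissible} if $q(x)\le2\eps$ and $|-x+gX\phi(x)|\le\sqrt{n/m}$. We claim that \eqref{defect} holds during an admissible step, and that $\phi(x)$ and $\phi'(x)y$ lie in $V$ up to relative errors $e^{-L}$. Indeed, $\max_i|v_i|\le C\sqrt{m/n}\,|v|$ on $W$. The projected field $-v+g\Pi_WX\phi(v)$ is thus holomorphic and $C$-Lipschitz on a complex ball in $W$ of radius $C^{-1}\sqrt{n/m}$ around $x$. Its solution and its tangent solutions are holomorphic in a disc $|t|\le1/C$. By induction their Taylor coefficients up to order $L$ are the computed ones. Cauchy's estimate proves the claim when $h_0$ is small.

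Next we decompose the nonlinearity. With $\mathsf z$ standard normal and $q=q(x)$, put
\[
\alpha=\E\phi'(\sqrt q\,\mathsf z)=1-q+O(q^2),\qquad
\beta=\E[\phi'(\sqrt q\,\mathsf z)(\mathsf z^2-1)]=-2q+O(q^2).
\]

\begin{lemma}\label{wick}
Outside an event of probability $e^{-L}$ the following holds. If $x,y\in W$, $q(x)\le2\eps$, and $\phi(x),\phi'(x)y$ lie in $K$ up to relative errors $e^{-L}$, then
\[
\phi(x)=\alpha x+f+O(\kappa\eps^2|x|),\qquad
\phi'(x)y=\alpha y+\beta\frac{x\cdot y}{|x|^2}x+f'+O(\kappa\eps^2|y|)
\]
with $f,f'\in F$. For two such pairs $(x,y)$ and $(\tilde x,\tilde y)$,
\begin{align*}
f\cdot\tilde f&=\tfrac23n^{-2}(x\cdot\tilde x)^3+O(\kappa\eps^2|x||\tilde x|),\\
f'\cdot\tilde f'&=n^{-2}\big[2(x\cdot\tilde x)^2(y\cdot\tilde y)+4(x\cdot\tilde x)(x\cdot\tilde y)(y\cdot\tilde x)\big]+O(\kappa\eps^2|y||\tilde y|).
\end{align*}
\end{lemma}

\begin{proof}
Let $\psi(s)$ be $\phi(s)/s-1$ or $\phi'(s)-1$, and let $\Psi(s,\tilde s)$ be $\psi(s)$ or $\psi(s)\psi(\tilde s)$. Then $\Psi$ is Lipschitz and $|\Psi|\le C\min(1,s^2)$. Take $x=Ga$, $\tilde x=G\tilde a$, $y=Gb$, $\tilde y=G\tilde b$ with fixed $|a|^2,|\tilde a|^2\le3\eps$ and unit $b,\tilde b$. The variables $\Psi(x_i,\tilde x_i)y_i\tilde y_i$ are i.i.d., and their $l$-th absolute moments are at most $\eps^2C^l\,l!$ for $l\ge2$. Apply Bernstein's inequality on a net of mesh $n^{-10}$, which has $e^{O(m\log n)}$ points. By \eqref{par}, their average is within $C\kappa\eps^2$ of its expectation, uniformly in $a,\tilde a,b,\tilde b$.

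Both $\phi(x)-x$ and $\phi'(x)y-y$ have the form $v=\psi(x)y$, with $y=x$ in the first case. The first choice of $\Psi$ identifies $\Pi_Wv$ with the projection on the first Gaussian chaos. This gives the terms with $\alpha$ and $\beta$. The second choice identifies the inner products of the vectors $v-\Pi_Wv$ with those of the higher chaoses. Their leading terms are the Wick products $-\frac13{:}x^3{:}$ and $-{:}x^2y{:}$, and the rest contributes a relative error $O(\eps^3)$. Wick's formula gives the two displayed expressions. In all these formulas, replacing $a\cdot b$ by $x\cdot y/n$ costs $O(\eps\sqrt{m/n})$.

Finally, $|v|\le C\eps|y|$ and $\|\Pi_W\Pi_F\|\le C\sqrt{m/n}$. So the $F$-component of $v$ in $K=F\oplus W$ equals $v-\Pi_Wv+O(\kappa\eps^2|y|)$.
\end{proof}

We now identify $K$, through $(\pi,\iota)$, with a subspace of $(E,|\cdot|_E)\oplus\ell^2(\Z;\R^m)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of this space. On $K$ they agree with the Euclidean ones up to a relative error $O(\kappa)$. Extend $S$ to $E$ as the rotation $A/|z|$, and put $\nabla=S-I$. Then $S$ is orthogonal and $X=S+O(\kappa\eps^2)$ on $V$. The space $F$ is the part of degree zero, and $W$ lies in the sum of $E$ and the positive degrees.

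Let $y$ be any linear combination of the tangent curves. Change time by $\mathrm dt_{\rm new}=g\alpha\dd t$, where $g\alpha=1+O(\eps)$. From now on $t$ is the new time. Write
\[
x=\sigma u,\qquad y=\sigma(w+\gamma u),\qquad
\frac{\dot\sigma}\sigma=1-\frac1{g\alpha},\qquad
\dot\gamma=\frac\beta\alpha\Big(\gamma+\frac{u\cdot w}{|u|^2}\Big),
\]
with $\|u_0\|=1$ and $\gamma_0=0$. Divide $f$ and $f'$ by $\alpha\sigma$. During admissible steps, and while $q\le2\eps$, Lemma~\ref{wick} gives
\begin{align}
\dot u&=\nabla u+Sf+O(\kappa\eps^2\|u\|),\label{ueq}\\
\dot w&=\nabla w+S(f'-\gamma f)+\dot\gamma\nabla u+O\big(\kappa\eps^2(\|w\|+|\gamma|\|u\|)\big).\label{weq}
\end{align}

\subsection{Two deterministic lemmas}
Both equations have the form
\begin{equation}\label{gen}
\dot v=\nabla v+Sf+e,\qquad v\in W,\quad f\in F,
\end{equation}
where $e$ has no components of negative degree. Since $\langle Sv,Sf\rangle=0$,
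\begin{equation}\label{energy}
\partial_t\|v\|^2=-\|\nabla v\|^2-2\langle\nabla v,Sf\rangle+2\langle v,e\rangle
\le-\tfrac12\|\nabla v\|^2+2\|f\|^2+2\|v\|\|e\| .
\end{equation}
Let $v^{(j)}$ be the component of degree $j$, and let $\mathcal L\Delta(j)=\Delta(j+1)+\Delta(j-1)-2\Delta(j)$. For two solutions, the function $\Delta(j)=\langle v,S^j\tilde v\rangle$ satisfies
\begin{equation}\label{corr}
\dot\Delta(j)=\mathcal L\Delta(j)+v^{(1+j)}\cdot\tilde f+f\cdot\tilde v^{(1-j)}+O(\|e\|\|\tilde v\|+\|v\|\|\tilde e\|),
\end{equation}
and $|\mathcal L\Delta|\le\|\nabla v\|\|\nabla\tilde v\|$. We write $p_s(j)=e^{-s}s^j/j!$, so that $e^{s\nabla}=\sum_jp_s(j)S^j$ and $\int_0^\infty p_s(j)\dd s=1$.

\begin{lemma}\label{transport}
Let $v$ solve \eqref{gen} on $[0,t]$, where $t\le2T$. Suppose that $\|f\|\le\eps B$, that $\|e\|\le\delta\eps^2B$ with $N^{-d}\le\delta\le1$, and that $\|\nabla v_0\|+\sup_j|v_0^{(j)}|\le\eps B$. Then
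\[
\|\nabla v_t\|\le N\eps B,\qquad |v_t^{(j+1)}|\le CN^2\eps B\quad(0\le j\le R).
\]
If $t\ge2R$, then for $0\le j\le R$ also
\[
v_t^{(j+1)}=\int_0^tp_s(j)f_{t-s}\dd s+O(N^2\delta\eps B),\qquad
\int_0^tp_s(j)\|v_{t-s}-S^{-j}v_t\|\dd s\le CN^2\sqrt\eps\,B .
\]
\end{lemma}

\begin{proof}
We use Duhamel's formula. The forcing $f$ contributes $\int_0^tp_s(j)f_{t-s}\dd s$ to $v_t^{(j+1)}$. To the same component of $\nabla v_t$ it contributes at most $\eps B\int_0^t|\partial_sp_s(j)|\dd s\le C\eps B/\sqrt{j+1}$, and degrees $j>n$ are negligible. Its total contribution to $\|\nabla v_t\|$ is thus at most $C\eps B\sqrt{\log n}$. Since $\|\nabla e^{s\nabla}\|\le Cs^{-1/2}$, the error $e$ contributes at most $C\eps^2B\sqrt T$. This proves the first bound.

The error contributes at most $\delta\eps^2B\sum_{i\le j+1}\int p_s(i)\dd s\le(j+2)\delta\eps^2B$ to $v_t^{(j+1)}$. The initial value contributes at most $\eps B\sum_{i\le j+1}p_t(i)$, which is exponentially small when $t\ge2R$. This proves the two statements about components.

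Finally, $\|v_t-e^{s\nabla}v_{t-s}\|\le\eps B\sqrt s+\eps^2Bs$ and $\|(e^{s\nabla}-S^j)v\|\le(\sqrt s+|s-j|)\|\nabla v\|$. Integrate these bounds against $p_s(j)\dd s$, which has mean and variance $j+1$.
\end{proof}

Let $\mathsf B_s$ be the random walk on $\Z$ with generator $\mathcal L$, started at zero. For a potential $\mathsf V_t(j)$ set
\[
\mathcal Z(s,t)=\E\exp\int_s^t\mathsf V_{s'}(\mathsf B_{t-s'})\dd s' .
\]

\begin{lemma}\label{fk}
Suppose that $0\le\mathsf V_t\le4\eps^2$ and that $\mathsf V_t$ is a positive definite function on $\Z$, for $t$ in an interval $[0,t_*]\subset[0,2T]$. Then
\begin{equation}\label{harnack}
\mathcal Z(0,s)\le\mathcal Z(0,s)\mathcal Z(s,t)\le N^3\mathcal Z(0,t)\qquad(s\le t).
\end{equation}
Let $\dot\Delta=\mathcal L\Delta+\mathsf V\Delta+\mathsf r$, where $|\Delta_t|\le\Delta_t(0)$ and $\Delta_0=1+o(1)$ on $[-R,R]$. Put $\Delta_t^*=\sup_{s\le t}\Delta_s(0)$. Suppose that $|\mathsf r_t|\le n\Delta_t^*$ everywhere, and that $|\mathsf r_t|\le\varrho_t\Delta_t^*$ on $[-R,R]$ with $\int\varrho_t\dd t\le N^{-7}$. Then $\Delta_t(0)=(1+o(1))\mathcal Z(0,t)$ uniformly.
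\end{lemma}

\begin{proof}
The walk travels a distance $R/2$ with probability at most $e^{-N^3/C}$, while the exponential weights lie in $[1,e^{8N}]$. Such paths are negligible below.

We have $\mathcal Z(0,t)=\sum_j\mathsf p(j)\mathsf h_s(j)$. Here $\mathsf p(j)$ is the part of $\mathcal Z(s,t)$ coming from $\mathsf B_{t-s}=j$, and $\mathsf h$ solves $\dot{\mathsf h}=(\mathcal L+\mathsf V)\mathsf h$ with $\mathsf h_0=1$. Both functions are nonnegative. They are also positive definite, because the heat flow and multiplication by $e^{\mathsf V\mathrm dt}$ preserve this property. Let $\nu$ be the spectral measure of $\mathsf h_s$. On $|\theta|\le1/R$ we have $\hat{\mathsf p}(\theta)\ge\mathcal Z(s,t)/2$. The function $(1-R|\theta|)_+$ has nonnegative Fourier coefficients, so
\[
\mathcal Z(0,t)=\int\hat{\mathsf p}\dd\nu\ge\frac{\mathcal Z(s,t)}2\int(1-R|\theta|)_+\dd\nu
\ge\frac{\mathcal Z(s,t)}{CR}\sum_{|j|\le R}\mathsf h_s(j).
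\]
For $s\ge\eps^{-2}$ the function $\mathsf h_s$ is comparable to $e^{\eps^{-2}\mathcal L}\mathsf h_{s-\eps^{-2}}$, and this heat kernel is bounded by $C\eps$. For $s\le\eps^{-2}$ it is comparable to one. In both cases $\mathcal Z(0,s)=\mathsf h_s(0)\le C\eps\sum_{|j|\le R}\mathsf h_s(j)$. This proves \eqref{harnack}.

Let $M=\sup_t\Delta_t(0)/\mathcal Z(0,t)$. The Feynman--Kac formula and two applications of \eqref{harnack} give
$|\Delta_t(0)/\mathcal Z(0,t)-1|\le o(1)+2M/N$. Hence $M\le2$, and the claim follows.
\end{proof}

\subsection{Proof of Lemma~\ref{pseudo}}
We write $u_t^*=\sup_{s\le t}\|u_s\|$ and define $w_t^*$ in the same way.

\smallskip
\emph{Step 1: The orbit.} We argue by continuity. Suppose that up to time $t_*\le2T$ all steps are admissible, $q\le2\eps$, and $u^*\le N^2\|u\|$. Since $u_0\in E$, we have $\|\nabla u_0\|\le2\omega\le\eps$. Lemma~\ref{transport} with $B=Cu_t^*$ gives $\|\nabla u\|\le CN^3\eps\|u\|$. By \eqref{energy},
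\begin{equation}\label{logu}
-N^C\eps^2\le\partial_t\log\|u\|^2\le-\frac{\|\nabla u\|^2}{2\|u\|^2}+C\eps^2 .
\end{equation}
Consequently $\partial_t\log\|x\|=\eps-\|x\|^2/n+O(\kappa\eps)$. It follows that $q\le3\eps/2$ throughout, and that $q=\eps(1+O(\kappa))$ for $t\ge t_1:=L/\eps$. Also $|\dot x|\le CN^3\eps|x|=o(\sqrt{n/m})$, so the next step is admissible.

Put $\Delta_t(j)=\langle u_t,S^ju_t\rangle$ and
\[
\mathsf V_t(j)=\tfrac23\eps^2(1+\delta_{j0})\,\Delta_t(j)^2/\Delta_t(0)^2 .
\]
This potential is positive definite. Let $t\ge2t_1$ and $0\le j\le R$. By Lemmas~\ref{transport} and~\ref{wick}, up to errors $O(N^{C-d}\eps^2u_t^{*2})$,
\[
u_t^{(j+1)}\cdot f_t\approx\frac23\eps^2\int_0^tp_s(j)\frac{\langle u_{t-s},u_t\rangle^3}{\|u_{t-s}\|^2\|u_t\|^2}\dd s
\approx\frac23\eps^2\frac{\Delta_t(j)^3}{\Delta_t(0)^2}.
\]
In the second step we replaced $u_{t-s}$ by $S^{-j}u_t$. Thus \eqref{corr} reads $\dot\Delta=\mathcal L\Delta+\mathsf V\Delta+\mathsf r$. In the notation of Lemma~\ref{fk}, $\varrho_t\le N^{C-d}\eps^2$ for $t\ge2t_1$, and $\varrho_t\le N^C\eps^2$ before. So $\int\varrho_t\dd t\le N^{-7}$ if $d$ is large. The crude bound on $\mathsf r$ is immediate, and $\Delta_0(j)=\cos(j\arg z)=1+o(1)$ for $|j|\le R$.

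Let $\mathcal Z_1$ and $\mathcal Z_3$ correspond to the potentials $\mathsf V$ and $3\mathsf V$. Lemma~\ref{fk} gives
\begin{equation}\label{Z1}
\|u_t\|^2=(1+o(1))\mathcal Z_1(0,t).
\end{equation}
By \eqref{harnack}, $u_t^*\le2N^{3/2}\|u_t\|$. All assumptions have been improved, so they hold on the whole time interval. This proves \eqref{defect} and (a).

\smallskip
\emph{Step 2: Growth of $\mathcal Z_1$.} Let $T/2\le t\le2T$. Since $\mathcal Z_1\ge1$, \eqref{logu} and \eqref{Z1} give $\int_0^t\|\nabla u\|^2/\|u\|^2\dd s\le C\eps^2t$. Moreover $\Delta(j)\ge\Delta(0)-j^2\|\nabla u\|^2/2$. So for at least half of the times in $[0,t]$ we have $\mathsf V(j)\ge\eps^2/6$ on $|j|\le1/(C\eps)$.

Condition the walk to stay in $[-H/\eps,H/\eps]$ up to time $t$, where $H$ is a large constant. This event has probability at least $e^{-CN/H^2}$. The conditional law at any time is a normalized product of two symmetric unimodal functions. It therefore gives mass at least $1/(CH)$ to $|j|\le1/(C\eps)$. Jensen's inequality yields
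\begin{equation}\label{grow}
\mathcal Z_1(0,t)\ge\exp\Big(\frac N{CH}-\frac{CN}{H^2}\Big)\ge e^{3c_0N}
\end{equation}
for suitable absolute $H$ and $c_0$. The $E$-component of \eqref{ueq} gives $|\pi u_t|_E\le1+C\kappa Nu_t^*$. Together with \eqref{Z1}, \eqref{grow} and Proposition~\ref{shift}, this proves $|\Pi_Ex|\le N^{-2}|x|$.

\smallskip
\emph{Step 3: An upper bound for tangent curves.} The variable $\gamma$ relaxes towards $-u\cdot w/|u|^2$ at the rate $-\beta/\alpha$. This rate lies in $[0,C\eps]$ and is at least $\eps$ after time $t_1$. By \eqref{logu}, $\|u\|$ grows at a rate at most $C\eps^2$, and $\eps^2t_1\le1$. Hence
\begin{equation}\label{gam}
(|\gamma_t|+\eps^{-1}|\dot\gamma_t|)\,\|u_t\|\le C\sup_{s\le t}\frac{|u_s\cdot w_s|}{|u_s|}\le Cw_t^* .
\end{equation}
Now \eqref{weq} and \eqref{energy} give $\partial_t\|w\|^2\le CN^3\eps^2w^{*2}$. This argument applies to any initial vector in $W$ at any starting time $s$. It gives
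\[
|y_t|/|y_s|\le e^{CN^4}|x_t|/|x_s| .
\]
For each grid time $s$ and each column of $X$, run a separate exploration that computes the same curve $x$ and the tangent curve starting from that column at time $s$. There are at most $n^C$ such explorations. Multiplying by $X^{-1}$, we obtain approximate propagators that satisfy the last bound and have relative defect $n^Ce^{-L}$. Duhamel's formula then gives (c).

\smallskip
\emph{Step 4: A growing tangent curve.} Return to the curves \eqref{init}, and take a linear combination with a unit coefficient vector. Then $w_0=T^{-1/2}\sum_{j=1}^TS^jf$ for a unit vector $f\in F$. By \eqref{gam}, Lemma~\ref{transport} applies to $w$ with $B=CN^3w_t^*$. Put
\[
M_t(j)=\langle w_t,S^ju_t\rangle/\|u_t\| .
\]
By \eqref{corr} and \eqref{logu}, for $|j|\le R$,
\[
|\dot M_t(j)|\le N^C\eps^2w_t^*,\qquad |M_t(j+1)-M_t(j)|\le N^C\eps w_t^* .
\]
Consider a grid with spacing $N^{-d}\eps^{-2}$ in $t$, starting at $t=0$, and spacing $N^{-d}\eps^{-1}$ in $j\in[-R,R]$. It has at most $CN^{2d+3}<k_1$ points. Since $M$ is linear in the coefficient vector, we can choose the latter so that $M$ vanishes on the grid. Then $|M_t(j)|\le N^{C-d}w_t^*$ for all $t$ and $|j|\le R$. The left side of \eqref{gam} is then also at most $N^{C-d}w_t^*$.

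We repeat the computation of Step 1 for $\tilde\Delta_t(j)=\langle w_t,S^jw_t\rangle$, using the last formula of Lemma~\ref{wick}. All terms containing $\gamma$ or $\dot\gamma$ are now errors. So is the term with coefficient $4$, because it contains the factor $\langle u_{t-s},w_t\rangle\approx\|u_t\|M_t(-j)$. The remaining term has coefficient $2$ in place of $2/3$. Hence
\[
\partial_t\tilde\Delta=\mathcal L\tilde\Delta+3\mathsf V\tilde\Delta+\mathsf r,\qquad\tilde\Delta_0(j)=(1-|j|/T)_+,
\]
with the same bounds on $\varrho_t$ as before. Lemma~\ref{fk} gives $\|w_t\|^2=(1+o(1))\mathcal Z_3(0,t)$. In particular $w^*\le N^2\|w\|$, so $|\gamma|\|u\|=o(\|w\|)$. Therefore
\[
\frac{|y_t|^2}{|x_t|^2}=(1+o(1))\frac{\mathcal Z_3(0,t)}{\mathcal Z_1(0,t)} .
\]
For $t\le3t_1$ the right side is $1+o(1)$. By Jensen's inequality $\mathcal Z_3\ge\mathcal Z_1^3$, so \eqref{grow} completes the proof of (b). \qed

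\section{The adapted norm: Proof of Proposition~\ref{norm}}\label{sec:norm}

Put $k_0=3/\xi$. We first bound the terms of the perturbation series. Consider a finite graph of fixed size. Each vertex carries one of the tensors $\sqrt nH_k$ with $k\le k_0$, or a vector $\sqrt no_i$. Each leg of a tensor is either contracted with a deterministic unit vector, or joined to another leg through a deterministic matrix with $\|M\|_\diamond\le2$. Let $\mathcal T$ be the resulting number.

\begin{lemma}\label{net}
For every fixed $l\in\mathbb N$ we have $\E|\mathcal T|^{2l}\le n^{o(1)}$.
\end{lemma}

\begin{proof}
An entry of $\sqrt nH_k$ is $\sqrt n$ times the centred average over $i$ of $\prod_{j=0}^k\sqrt nO_{ia_j}$. The columns of $\sqrt nO$ that occur here are obtained from Gaussian vectors by the Gram--Schmidt procedure. The coefficient matrix of this procedure is $I+O(n^{-1/2}\log n)$, outside an event of superpolynomially small probability. Hence every fixed moment of every entry is $n^{o(1)}$. The same holds for $\sqrt no_i$.

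The expectation of the tensor product of all vertices in $|\mathcal T|^{2l}$ is invariant under the orthogonal group. By the first fundamental theorem of invariant theory, it is a linear combination of pairings of the legs. The coefficient of a pairing is the entry at a multi-index that gives distinct values to its pairs. It is therefore $n^{o(1)}$.

Each pairing splits the graph into paths between unit vectors and closed loops. A path is bounded by a product of operator norms. A loop with at least two matrices is bounded by a product of Hilbert--Schmidt norms. A loop with one matrix equals its trace. All these factors are $O(1)$.
\end{proof}

Call the maps $n^{1/2-2k\xi}MH_k$ with $M\in\mathfrak M$ \emph{operations}. A \emph{pure vector} is obtained from $r,\bar r$ by a tree of operations with $k\le k_0$. A \emph{chain} is the linear map obtained from such a tree by leaving one leaf free; the identity is a chain. The \emph{size} is the number of operations. Let $j_0=\lceil2/\xi\rceil$. We claim that with high probability, for all sizes $j\le k_0j_0+1$,
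\begin{equation}\label{pure}
|y|\le n^{-j\xi},\quad|y|_\infty\le n^\xi\quad\text{for pure vectors},\qquad
\|\mathcal C\|\le n^{1/2-j\xi}\quad\text{for chains}.
\end{equation}
Indeed, apart from the factors $n^{-2k\xi}$, the numbers $|y|^2$ and $\sqrt n\,o_i\cdot y$ are of the form treated in Lemma~\ref{net}. So is the squared norm of each column of a chain. There are polynomially many such numbers, and Markov's inequality gives \eqref{pure}. Directly from the definition we also have the crude bound
\begin{equation}\label{crude}
|H_k(y_1,\dots,y_k)|\le C|y_1|\prod_{j\ge2}|y_j|_\infty ,
\end{equation}
where $C$ depends only on $k_0$.

Let $\mathcal B$ be the Euclidean ball of radius $n^{-2}$. Let $\mathcal S$ consist of the pure vectors of size less than $j_0$, together with the images of $\mathcal B$ under chains of size less than $j_0$. Vectors of the second kind satisfy $|y|\le n^{-3/2}$ and $|y|_\infty\le n^{-1}$. The set $\mathcal S$ is closed under all operations, as the following four cases show.
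\begin{enumerate}
\item If $k>k_0$, then by \eqref{crude} the output has norm at most $Cn^{1/2-k\xi}$ and lies in $\mathcal B$.
\item If at least two inputs are of the second kind, then by \eqref{crude} the output has norm at most $Cn^{-2-k\xi}$ and lies in $\mathcal B$.
\item If $k\le k_0$ and all inputs are pure, the output is pure. If its size is at least $j_0$, it lies in $\mathcal B$ by \eqref{pure}.
\item If $k\le k_0$ and exactly one input is of the second kind, its chain is extended. If the new size is at least $j_0$, the new chain maps $\mathcal B$ into $\mathcal B$ by \eqref{pure}.
\end{enumerate}
Let $\|\cdot\|_*$ be the norm whose unit ball is the closed absolutely convex hull of $\mathcal S$. The three stated properties of the norm are immediate. By multilinearity every operation has norm at most one. By \eqref{crude}, changing $M$ by $n^{-3}$ changes the output on unit vectors by an element of $\mathcal B$. This accounts for the factor two. \qed

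\section{Reduction to a shift: Proof of Proposition~\ref{shift}}\label{sec:shift}

Let $K_j'=K_{j-1}+\R f_j$, and write $Xe_j=\nu_j+\beta_jh_j$ with $\nu_j\in K_j'$, $\beta_j>0$ and a unit vector $h_j\perp K_j'$. Given the past, $\nu_j$ is Gaussian with covariance $\Pi_{K_j'}/n$. We have $|\beta_j^{-2}-1|\le L/\sqrt n$ except with probability $e^{-L^2/C}$. By definition,
\begin{equation}\label{rec}
\iota h_j=\beta_j^{-1}(S\iota e_j-\iota\nu_j),\qquad\pi h_j=\beta_j^{-1}(A\pi e_j-\pi\nu_j).
\end{equation}

\emph{Step 1: An exact identity.} Regard $\iota y$ as a vector valued polynomial on the unit circle. Let $\mathsf T_y$ be multiplication by this polynomial, acting on the scalar Hardy space. Put
\[
[y]=\mathsf T_y\mathsf T_y^*=\sum_{s\ge0}S^s(\iota y)(\iota y)^*S^{*s},\qquad
\mathcal M_j=\sum_{i\le j}\big([h_i]-S[e_i]S^*\big).
\]
The space $K_j\ominus E$ has the orthonormal basis $(f_i,h_i)_{i\le j}$. It also has the basis $(e_i,\varphi_i)_{i\le j}$, where $(\varphi_i)$ is an orthonormal basis of $K_j\ominus V_j$. Let $\mathcal K_j$ be the sum of $(\iota y)(\iota y)^*=[y]-S[y]S^*$ over an orthonormal basis. Its nonzero eigenvalues are the squares of the nonzero singular values of $\iota$ on $K_j\ominus E$. We sum $[y]$ in the first basis and $S[y]S^*$ in the second. On the Hardy space $H^2(\C^j)$ this gives
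\begin{equation}\label{ident}
\mathcal K_j=I+\mathcal M_j-\Theta_j\Theta_j^*,
\end{equation}
where $\Theta_j$ is multiplication by the \emph{square} matrix polynomial with columns $S\iota\varphi_i$.

\smallskip
\emph{Step 2: Consequences of $\|\mathcal M_j\|\le\mu$.} The operator $\mathcal K_j$ has finite rank, and the essential norm of a Toeplitz operator is the supremum norm of its symbol. So \eqref{ident} shows that $\|\Theta_j(z)\Theta_j(z)^*-I\|\le\mu$ for $|z|=1$. In particular $\|\mathsf T_\varphi\|\le2$ for all unit vectors $\varphi\in K_{j+1}'\ominus V_j$.

Since the symbol is square, also $\|\Theta_j^*\Theta_j-I\|\le\mu$. The spectrum of $\Theta_j\Theta_j^*$ is therefore contained in $\{0\}\cup[1-\mu,1+\mu]$. By \eqref{ident},
\begin{equation}\label{dich}
\operatorname{Spec}\mathcal K_j\subset[0,2\mu]\cup[1-\mu,1+\mu].
\end{equation}

\emph{Step 3: The martingale estimate.} Stop the exploration when $\|\mathcal M_j\|$ first exceeds $\mu$. Up to that round, Step 2 provides an orthonormal basis of $K_j'\ominus E$ whose elements satisfy $\|\mathsf T_y\|\le2$. At each point of the circle, $\iota\nu_j$ is thus Gaussian with total variance at most $Cm/n$. It has degree at most $m$, so its supremum is controlled by $Cm$ points. Hence $\|\mathsf T_{\nu_j}\|\le L\sqrt{m/n}$ except with probability $e^{-L^2/C}$. By \eqref{rec},
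\[
[h_j]-S[e_j]S^*=-\big(S\mathsf T_{e_j}\mathsf T_{\nu_j}^*+\mathsf T_{\nu_j}\mathsf T_{e_j}^*S^*\big)+O\Big(\frac L{\sqrt n}+\frac{L^2m}n\Big).
\]
After a symmetric truncation of $\nu_j$, the first term is a martingale difference of norm at most $4L\sqrt{m/n}$.

The partial sums have the form $\sum_{s\ge0}S^sMS^{*s}$, with $M$ supported in degrees at most $m$. Such an operator is block tridiagonal in blocks of $m+1$ degrees, and it is translation invariant after the first block. Its norm is at most three times that of its compression to the first three blocks. We may therefore apply the matrix Azuma inequality \cite[Theorem 7.1]{Tr} in dimension $O(m^2)$. It says that a self-adjoint martingale in dimension $D$, with $m$ increments of norm at most $b$, has norm larger than $Lb\sqrt m$ with probability at most $2De^{-L^2/8}$. We obtain $\|\mathcal M_j\|\le CL^2m/\sqrt n<\mu$ for all $j$, so the exploration is never stopped.

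We now show by induction that all squared singular values of $\iota$ on $K_j\ominus E$ lie in $[1-\mu,1+\mu]$. Adjoining $f_j$ preserves this property. The space $\iota K_j'$ is the sum of a part of degree zero and $S\iota V_{j-1}$. Since $e_j\perp V_{j-1}$, the vector $S\iota e_j$ has norm $1+O(\mu)$ and is orthogonal to $\iota K_j'$ up to $O(\mu)$. By \eqref{rec} the same holds for $\iota h_j$. All singular values on $K_j\ominus E$ are thus $1+O(\mu)$, and \eqref{dich} restores the constant.

\smallskip
\emph{Step 4: The planted plane.} Let $\Xi_j$ be the squared Hilbert--Schmidt norm of $\pi$ on $K_j\ominus V_j$. Then $\Xi_j-\Xi_{j-1}=|\pi h_j|^2-|\pi e_j|^2$. Stop when $\Xi_j$ first exceeds $L^4m/n$. Until then $|\pi e_i|^2\le L^4m/n$, so $\pi$ has norm at most $2L^2m/\sqrt n\le\mu$ on $K_j'\ominus E$. In particular $\pi\nu_j$ has variance $O(1/n)$, and we may assume $|\pi\nu_j|\le L/\sqrt n$. By \eqref{rec},
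\[
\Xi_j-\Xi_{j-1}\le-2(A\pi e_j)\cdot\pi\nu_j+\frac{CL^2}n+\frac{CL}{\sqrt n}\cdot\frac{L^4m}n .
\]
The Gaussian martingale has quadratic variation at most $CL^4m^2/n^2$. Hence $\Xi_j\le CL^3m/n$ for all $j$, except with probability $e^{-L^2/C}$. Again there is no stopping, so $\pi$ has norm at most $\mu$ on $K\ominus E$. Together with Step 3 this proves the first two assertions.

Finally, $F\perp E$, and the matrix $(f_i\cdot Xe_j)$ is triangular with independent $\mathcal N(0,1/n)$ entries for $i\le j$. Its norm is at most $C\sqrt{m/n}$. The vectors $\Pi_{E^\perp}Xe_j$ are orthonormal up to $C\sqrt{m/n}$ in operator norm. Both facts hold with probability at least $1-e^{-m}$, and they give the last assertion. \qed

\appendix
\section{Proof of Proposition~\ref{res}}

Write $G(z)=(z-X)^{-1}$, $z=z_1+\ii z_2$ and $\delta=|z|^2-1$. The following tail bound plays the role of the least singular value estimate in \cite{CESX}. The density formula in its proof is closely related to the supersymmetric representation of \cite{CES}.

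\begin{lemma}\label{tail}
For $n^{-1/2}\le\delta\le\sqrt{2\log n/n}$ and $K\ge\log n$,
\[
\P\big(\|G(z)\|_\HS\ge Kn^{3/4}\big)\le K^{-1/2}(\log n)^C\big(e^{-n\delta^2/2}+e^{-nz_2^2/2}\big).
\]
\end{lemma}

\begin{proof}
Let $a$ be an independent complex Gaussian vector with covariance $I/n$, and let $x=G(z)a$. By the Paley--Zygmund inequality it suffices to bound the probability that
\[
y:=|x|^{-2}\le y_0:=2K^{-2}n^{-1/2}.
\]
The density of $x$ is $(n/\pi)^n\E[|\det(z-X)|^2e^{-n|(z-X)x|^2}]$. After a phase and a real rotation, $\hat x=x/|x|=c_1e_1+\ii c_2e_2$ with $c_1\ge c_2\ge0$. Under the uniform law on the sphere, $\sigma=4c_1^2c_2^2=1-|\hat x\cdot\hat x|^2$ has density $\frac{n-1}2\sigma^{(n-3)/2}$. Put
\[
D=(y+2c_1^2)(y+2c_2^2)=\sigma+2y+y^2,\qquad t=1-\sigma/D\asymp y/D .
\]
A Gaussian integration over the first two columns gives
\[
\E e^{-n|(z-X)x|^2}=y^nD^{-n/2}\exp\Big(-n\frac{|z|^2(y+\sigma)+2z_2^2(1-\sigma)}D\Big).
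\]

Let $\tilde\E$ be the expectation tilted by this weight, and put $t_i=y/(y+2c_i^2)$, so that $t_1\le y$ and $t_2\asymp t$. Under $\tilde\E$ the first two columns have independent Gaussian entries of variances $t_1/n$ and $t_2/n$. Their means are supported on the first two rows, where they equal
\[
(1-t_1)(z_1,-z_2c_2/c_1)\quad\text{and}\quad(1-t_2)(z_2c_1/c_2,z_1).
\]
The other columns keep their law. Let $m_i$ be the sum of the squared moduli of those $2\times2$ minors of the first two columns of $z-X$ that use $i$ rows outside $\{1,2\}$. Expand the determinant according to the set of random columns used among the last $n-2$. The terms are orthogonal, so
\[
\tilde\E|\det(z-X)|^2=\sum_{i=0}^2\tilde\E m_i\sum_j\binom{n-2-i}{j-i}\frac{j!}{n^j}|z|^{2(n-2-j)}
\le C\sqrt n\,|z|^{2n}\sum_{i=0}^2n^{-i/2}\tilde\E m_i .
\]

Let $M$ be the $n\times2$ matrix of the first two columns of $z-X$, with rows $3,\dots,n$ multiplied by $n^{-1/4}$. By the Cauchy--Binet formula and Hadamard's inequality, $\sum_in^{-i/2}m_i=\det M^*M\le|M\hat x|^2\|M\|_\HS^2$. From the means and variances above, and from $(1-t_2)/c_2\le CD^{-1/2}$, we get
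\[
\tilde\E|M\hat x|^2\le Cy(t+n^{-1/2})(1+z_2^2/D),\qquad
\tilde\E\|M\|_\HS^2\le C(t+n^{-1/2})^2+Cz_2^2/D .
\]
Since $M$ is Gaussian, the expectation of the product is at most a constant times the product of the expectations.

Put $s=\sqrt n\,t$ and $b=nz_2^2/D$. We use Stirling's formula and the inequalities
\[
|z|^2\frac{y+\sigma}D\ge|z|^2-\frac t2(1+\delta+y),\qquad(1-t)^{(n-3)/2}\le Ce^{-nt/2-nt^2/4}.
\]
The joint density of $(y,\sigma)$ on $y\le y_0$ is then at most
\[
C\sqrt n\,e^{-n\delta^2/2}\,D^{-3/2}\,(1+s)^3e^{s\sqrt n(\delta+y)/2-s^2/4}\,(1+b)(1+b/n)e^{-2b(1-\sigma)} .
\]

For $\sigma\ge1/2$ we have $s\le CK^{-2}$ and $b\asymp nz_2^2$. The integral over $\sigma$ of the last three factors is bounded, so this region contributes at most $CK^{-2}e^{-n\delta^2/2}$.

For $\sigma<1/2$ the last three factors are at most $Ce^{-nz_2^2/2}$, and $D^{-3/2}\le CD^{-3/4}s^{3/4}(\sqrt ny)^{-3/4}$. The factors containing $s$ are together at most $(\log n)^Ce^{n\delta^2/4}$. Finally $\int D^{-3/4}\dd\sigma\le C$ and $\int_0^{y_0}\sqrt n(\sqrt ny)^{-3/4}\dd y\le CK^{-1/2}$. This proves the lemma.
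\end{proof}

Let $\mathcal R$ be the union of $\{\Re z\ge\Lambda-\eta\}$ and $\{\delta\ge\sqrt{3\log n/(2n)}\}$, with the open discs of radius $\eta$ around $\lambda,\bar\lambda$ removed. By (K1) and (K2), with high probability $\mathcal R$ has distance at least $\eta$ from the spectrum. The function $zXG(z)$ is holomorphic on $\mathcal R\cup\{\infty\}$. By the maximum principle it suffices to bound it on $\partial\mathcal R$.

By \eqref{typ}, the $\eta$-neighbourhood of $\partial\mathcal R$ lies in the deterministic set
\[
\Omega=\Big\{z:\ \delta\le\sqrt{\tfrac{2\log n}n},\ \text{ and }\ \delta\ge\sqrt{\tfrac{\log n}n}\ \text{ or }\ z_1-1\ge\sqrt{\tfrac{\log n-7\log\log n}{8n}}\Big\}.
\]
Up to powers of $\log n$, its two parts have areas $n^{-1/2}$ and $n^{-3/4}$, and $e^{-n\delta^2/2}$ is at most $n^{-1/2}$ and $n^{-1/4}$ on them, respectively. Also $\int_\Omega e^{-nz_2^2/2}\dd^2z\le(\log n)^C/n$. Let $h=\log_+(n^{-3/4-\xi/2}\|G\|_\HS)$. Lemma~\ref{tail} gives
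\[
\E\int_\Omega h\dd^2z\le n^{-1-\xi/4}(\log n)^C .
\]
The function $h$ is subharmonic away from the spectrum. Markov's inequality and the mean value inequality on discs of radius $\eta/2$ show that, with high probability, $h\le1$ on all of $\partial\mathcal R$.

It remains to bound the trace. For fixed $z$, the line spanned by $G(z)e_i$ is determined by the rows of $X$ other than the $i$-th. Hence $|(XG)_{ii}|\le n^{-1/2}|Ge_i|\log n$, outside an event of superpolynomially small probability. Summing over $i$ gives $|\Tr XG|\le\|G\|_\HS\log n$. This holds simultaneously on a grid of mesh $n^{-10}$ in $|z|\le2$, and the resolvent identity extends it to $\partial\mathcal R$, up to a factor two. Since $\|X\|\le3$, Proposition~\ref{res} follows. \qed

\end{document}
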